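\documentclass[11pt,a4paper,reqno,oneside]{amsart}
\usepackage[margin=0.85in]{geometry}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ddd}{\,\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[The magnetic Neumann Laplacian on simply connected domains]
{Eigenvalues of the magnetic Neumann Laplacian on arbitrary simply connected domains}
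\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Neumann Laplacian with a constant magnetic field $\lambda$ on a bounded simply connected planar domain, with no assumption on the boundary. We find one non-magnetic operator that gives the exact leading term of every eigenvalue of order $o(\lambda)$. The remainder is uniform in the domain and in the index, and it is of optimal order. We also prove that the ground state energy grows linearly in $\lambda$ if and only if the domain is a John domain, and that it never decreases when the field is multiplied by at least a certain absolute constant. Finally, we determine the third critical field of Ginzburg--Landau theory on all these domains up to an absolute factor.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}

This paper asks how the boundary of a planar domain, however irregular, determines the low eigenvalues of the magnetic Neumann Laplacian.

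Throughout, $\Omega\subset\R^2$ is a bounded, simply connected domain and $A(x)=\frac12(-x_2,x_1)$. For $\lambda>0$, let $N_\lambda^\Omega$ be the self-adjoint operator in $L^2(\Omega)$ with quadratic form
\[
\int_\Omega|(\nabla-i\lambda A)u|^2\ddd x,\qquad u\in H^1(\Omega).
\]
We write $\Lambda_n(Q)$ for the $n$th Min-Max value of an operator $Q$. It is the $n$th eigenvalue whenever $Q$ has compact resolvent. The number $\Lambda_1(N_\lambda^\Omega)$ decides whether the normal state of a superconducting wire with cross-section $\Omega$ is linearly stable, see \cite{FHbook}.

The limit $\lambda\to+\infty$ has so far been treated for one type of boundary at a time, each with its own model operator. For smooth domains the model is the half-plane, and $\Lambda_1\sim\Theta_0\lambda$ with the de Gennes constant $\Theta_0$ \cite{HM,FHbook}. For curvilinear polygons, Bonnaillie-No\"el and Dauge \cite{BD} obtained linear growth with a coefficient given by infinite sectors. By a result of Kachmar and Sundqvist \cite{KS}, any convex corner lowers this coefficient. Recently, Koerner \cite{Ko} treated curvilinear polygons with an outward peak $\{0<x_1<b,\ a_-x_1^q<x_2<a_+x_1^q\}$, $q>1$, and found sublinear growth:
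\begin{equation}\label{eq:peak}
\Lambda_n(N_\lambda^\Omega)\sim\bigl((a_+-a_-)\lambda\bigr)^{\frac2{q+1}}\Lambda_n(T),
\qquad T=-\partial_s^2+\frac{s^{2q}}{12}+\frac{q(q-2)}{4s^2}\ \text{ in }L^2(0,\infty),
\end{equation}
with the Friedrichs realization of $T$. The pattern pointed out in \cite{Ko} is that stronger singularities produce lower eigenvalues. One would like to know the general law behind it, and exactly where linear growth stops.

Results without asymptotic assumptions are less complete. Colbois, L\'ena, Provenzano and Savo \cite{CLPS} proved $\Lambda_1<\lambda$ and, building on \cite{EKP}, a lower bound for smooth domains in terms of the rolling radius. For weak fields, the leading term is given by the torsional rigidity \cite{FH19}, and the torsion function also gives upper bounds for moderate fields \cite{KL}. Monotonicity of $\lambda\mapsto\Lambda_1(N^\Omega_\lambda)$ was proved by Fournais and Helffer \cite{FH07} for smooth domains, beyond a threshold depending on the domain. L\'ena and Sundqvist \cite{LS} proved it for the disc at all fields and asked whether the same holds for all smooth simply connected domains. In the nonlinear theory, the third critical field is known to be proportional to the Ginzburg--Landau parameter for smooth domains and domains with corners \cite{GP,FH06,BF}.

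\subsection{Main results}

Set $d(x)=\dist(x,\R^2\setminus\Omega)$, and let $W_\lambda\in H^1_0(\Omega)$ be the solution of
\[
-\Delta W_\lambda+\lambda W_\lambda=\lambda .
\]
Our two model operators have no magnetic field. They are
\[
S_\lambda^\Omega=-\Delta+\lambda W_\lambda,\qquad
P_\lambda^\Omega=-\Delta+\min\{\lambda,\lambda^2d^2\},
\]
both with Neumann conditions, that is, with form domain $H^1(\Omega)$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every bounded simply connected $\Omega$, every $\lambda>0$ and every $n\in\N$ one has $\Lambda_n(S_\lambda^\Omega)\le C\Lambda_n(N_\lambda^\Omega)$ and
\begin{equation}\label{eq:main}
\bigl|\Lambda_n(N_\lambda^\Omega)-\Lambda_n(S_\lambda^\Omega)\bigr|
\le\frac{C\,\Lambda_n(S_\lambda^\Omega)}{\sqrt{\log\bigl(2+\lambda/\Lambda_n(S_\lambda^\Omega)\bigr)}} ,
\end{equation}
where the right side is zero if $\Lambda_n(S_\lambda^\Omega)=0$. The order of the remainder as $\Lambda_n(S_\lambda^\Omega)/\lambda\to0$ cannot be improved.
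\end{theorem}

Thus $\Lambda_n(N_\lambda^\Omega)\sim\Lambda_n(S_\lambda^\Omega)$ whenever one of the two is $o(\lambda)$, even if $\Omega$ and $n$ vary with $\lambda$. This applies to cusps of any profile, spirals, infinitely many peaks and fractal boundaries alike. It also explains \eqref{eq:peak}: across a strip of width $w\ll\lambda^{-1/2}$, the mean of $\lambda W_\lambda$ is approximately $\lambda^2w^2/12$.

For the ground state, the constants can be moved from the energy to the field. This is additional information, because $\Lambda_1$ may grow very slowly with $\lambda$.

\begin{theorem}\label{thm:ground}
There is an absolute constant $K\ge1$ such that for every bounded simply connected $\Omega$ and every $\lambda>0$,
\[
\Lambda_1(P^\Omega_{\lambda/K})\le\Lambda_1(N_\lambda^\Omega)\le\Lambda_1(P^\Omega_{K\lambda}).
\]
In particular, $\Lambda_1(N_\mu^\Omega)\le\Lambda_1(N_\lambda^\Omega)$ whenever $\lambda\ge K^2\mu>0$.
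\end{theorem}

So the monotonicity asked for in \cite{LS} holds up to an absolute factor in the field. We do not settle whether this factor can be taken to be $1$.

Recall that $\Omega$ is a \emph{John domain} if there are $x_0\in\Omega$ and $c_J\in(0,1]$ such that every $x\in\Omega$ is joined to $x_0$ by an arc-length parametrized curve $\gamma$ in $\Omega$ with $\gamma(0)=x$ and $d(\gamma(\sigma))\ge c_J\sigma$. Lipschitz domains, slit discs and the von Koch snowflake are examples.

\begin{theorem}\label{thm:john}
Let $\Omega$ be bounded and simply connected.
\begin{enumerate}
\item[(i)] One has $\liminf_{\lambda\to+\infty}\Lambda_1(N^\Omega_\lambda)/\lambda>0$ if and only if $\Omega$ is a John domain.
\item[(ii)] If $\Omega$ is locally the subgraph of a H\"older function of exponent $1/q$, $q\ge1$, then
\[
\liminf_{\lambda\to+\infty}\lambda^{-\frac2{q+1}}\Lambda_1(N^\Omega_\lambda)>0.
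\]
\item[(iii)] For every $n$, $\Lambda_n(N_\lambda^\Omega)$ converges as $\lambda\to+\infty$ to the bottom $\Sigma\in[0,+\infty]$ of the essential spectrum of the non-magnetic Neumann Laplacian on $\Omega$.
\end{enumerate}
\end{theorem}

By (ii), the peaks in \eqref{eq:peak} give the slowest growth in their H\"older class.

Lastly, for $\kappa,H>0$ consider the Ginzburg--Landau functional
\[
\mathcal G(\Psi,\bA)=\int_\Omega|(\nabla-i\bA)\Psi|^2-\kappa^2|\Psi|^2+\frac{\kappa^2}2|\Psi|^4+|\curl\bA-\kappa H|^2\ddd x ,
\]
defined for those $\bA\in H^1_{\rm loc}(\Omega;\R^2)$ and $\Psi$ for which each term is integrable. The normal state $(0,\kappa HA)$ has energy zero. We call the sample \emph{superconducting} if $\inf\mathcal G<0$ and \emph{normal} otherwise, and we set
\[
H_*(\kappa)=\sup\{H>0\mid\Lambda_1(P^\Omega_{\kappa H})<\kappa^2\}\in[\kappa,+\infty].
\]

\begin{theorem}\label{thm:GL}
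Let $\Omega$ be bounded and simply connected.
\begin{enumerate}
\item[(i)] There is an absolute constant $K$ such that, for $\kappa\ge(2+2|\Omega|^{1/2})^{3/2}$, the sample is superconducting if $H<H_*(\kappa)/K$ and normal if $H>KH_*(\kappa)$.
\item[(ii)] For every $\varepsilon>0$ there is $M=M(\varepsilon,|\Omega|)$ such that, for $\kappa\ge M$ and $H\ge M\kappa$, the sample is superconducting if $\Lambda_1(S^\Omega_{\kappa H})<(1-\varepsilon)\kappa^2$ and normal if $\Lambda_1(S^\Omega_{\kappa H})>(1+\varepsilon)\kappa^2$.
\end{enumerate}
\end{theorem}

The lower third critical field is the infimum of the normal $H$, and the upper one is the supremum of the superconducting $H$. By Theorems \ref{thm:ground}--\ref{thm:GL}, they are $\mathcal O(\kappa)$ as $\kappa\to+\infty$ if and only if $\Omega$ is a John domain. For the domains of \cite{Ko}, formula \eqref{eq:peak} and the theorems above show that both are asymptotic to
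\[
(a_+-a_-)^{-1}\Lambda_1(T)^{-\frac{q+1}2}\,\kappa^q .
\]

\begin{remark}
Theorems \ref{thm:main} and \ref{thm:ground} fail without simple connectivity. On the annulus $\{1<|x|<1+w\}$, separation of variables gives $\Lambda_1(N_\lambda)\to\dist(\lambda/2,\Z)^2$ as $w\to0$, while both model potentials tend to zero.
\end{remark}

Several of our tools have a history. Lemma \ref{lem:current} is a localised form of the commutator bound of \cite{AHS}. Vortex lattices are standard trial states in superconductivity \cite{SS}. Optimizing the gauge for a given modulus appears in \cite{KMS}. Agmon estimates based on a Neumann landscape function go back to \cite{ADFJM}, and effective potentials for variable magnetic fields, accurate up to constants, are studied in \cite{Shen,Poggi}. Theorem \ref{thm:john}(i) is in the spirit of the characterization of John domains by Sobolev--Poincar\'e inequalities due to Buckley and Koskela \cite{BK}.

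The paper is organised as follows. Section \ref{sec:prelim} collects estimates for $W_\lambda$ and for the current. In Section \ref{sec:S} we show that the forms of $N_\lambda^\Omega$ and $S_\lambda^\Omega$ agree in a suitable singular gauge, up to the energy density weighted by $W_\lambda$, and that this error is small for states of low energy. Section \ref{sec:P} contains the bounds for the ground state. The main theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}

Under the dilation $x\mapsto\sqrt\lambda\,x$, the operator $N_\lambda^\Omega$ becomes $\lambda N_1^{\sqrt\lambda\Omega}$, and likewise for the model operators. In Sections \ref{sec:prelim}--\ref{sec:P} we therefore take $\lambda=1$. We write $N,S,W$ for $N_1^\Omega,S_1^\Omega,W_1$, and $\fn,\fs$ for the forms of $N,S$. Unless stated otherwise, $c$ and $C$ are positive absolute constants, integrals are over $\Omega$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. The open disc with centre $x$ and radius $r$ is $D(x,r)$. We set
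\[
\delta=\min\{1,d\},\qquad x^\perp=(-x_2,x_1),\qquad \nabla^\perp=(-\partial_2,\partial_1).
\]

For a smooth vector field $\bA$ on $\Omega$, let $\nabla_\bA=\nabla-i\bA$ and $H^1_\bA=\{u\in L^2(\Omega)\mid\nabla_\bA u\in L^2(\Omega)\}$. To $u\in H^1_\bA$ we attach
\[
g=|u|,\qquad j=\operatorname{Im}(\bar u\,\nabla_\bA u),\qquad J=|j|/g ,
\]
with $J=0$ where $u=0$. Then $g\in H^1(\Omega)$ and $|\nabla_\bA u|^2=|\nabla g|^2+J^2$. We write $B=\curl\bA$ and call $(\bA,u)$ an \emph{admissible pair} if in addition $Bg^2\in L^1(\Omega)$. Errors will be measured by
\[
\cR_\bA(u)=\int W|\nabla_\bA u|^2+W^2|u|^2,\qquad \cR=\cR_0 .
\]
Note that $\cR(g)\le\cR_\bA(u)$.

We use two classical facts on simply connected domains. The first is Ancona's Hardy inequality \cite{An},
\begin{equation}\label{eq:hardy}
\int\frac{\phi^2}{d^2}\le16\int|\nabla\phi|^2,\qquad\phi\in H^1_0(\Omega).
\end{equation}
The second is Beurling's estimate \cite[Chapter III]{GM}: Brownian motion started at $x$ reaches $\partial D(x,r)$ before leaving $\Omega$ with probability at most $C(d(x)/r)^{1/2}$.

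\subsection{The function $W$}

\begin{lemma}\label{lem:W}
One has $0<W<1$ and $c\delta^2\le W\le C\delta^{2/5}$ in $\Omega$. Moreover, $1-W\ge c$ on $\{d\le5\}$.
\end{lemma}
\begin{proof}
We have $W(x)=1-\mathbb E_xe^{-\tau}$, where $\tau$ is the exit time from $\Omega$ of Brownian motion with generator $\Delta$. Comparison with $D(x,d(x))$ gives $W\ge1-1/I_0(d)\ge c\delta^2$, where $I_0$ is the modified Bessel function. The mean exit time from $D(x,r)$ is $r^2/4$, so
\[
W(x)\le\mathbb E_x\min\{\tau,1\}\le r^2/4+C(d(x)/r)^{1/2}.
\]
The choice $r=d(x)^{1/5}$ gives the upper bound. Finally, with a probability $c>0$ the path up to time $1$ contains a loop winding around $\overline{D(x,5)}$. If $d(x)\le5$, such a loop cannot lie in the simply connected set $\Omega$, and then $\tau\le1$.
\end{proof}

\begin{lemma}\label{lem:cacc}
Let $\phi\in H^1_0(\Omega)$ be real with $|\phi|\le CW$ and $|\Delta\phi|\le C$. Then for all real $g\in H^1(\Omega)$,
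\[
\int W|\nabla\phi|^2g^2\le C\cR(g),\qquad
\Bigl|\int|\nabla\phi|^2g^2+\int\phi\,\Delta\phi\;g^2\Bigr|\le C\cR(g).
\]
In particular, $g\nabla\phi\in L^2(\Omega)$.
\end{lemma}
\begin{proof}
By truncation we may assume that $g$ is bounded. Set $X_\phi=\int W|\nabla\phi|^2g^2$. Testing $-\Delta\phi$ with $W\phi g^2\in H^1_0(\Omega)$ gives
\[
X_\phi+\int\phi g^2\,\nabla\phi\cdot\nabla W=-\int W\phi\,\Delta\phi\;g^2-2\int W\phi g\,\nabla\phi\cdot\nabla g
\le C\cR(g)+C\sqrt{X_\phi\cR(g)} .
\]
For $\phi=W$ the left side is $2X_W$, so $X_W\le C\cR(g)$. For general $\phi$, the second term on the left is at most $C\sqrt{X_\phi X_W}$ in modulus, and the first claim follows. Testing with $\phi g^2$ shows that the left side of the second claim equals $2|\int\phi g\nabla\phi\cdot\nabla g|\le C\sqrt{X_\phi\cR(g)}$.
\end{proof}

\subsection{The current}

\begin{lemma}\label{lem:current}
Let $(\bA,u)$ be an admissible pair, and let $\phi\in H^1_0(\Omega)$ be real and bounded with $g\nabla\phi\in L^2(\Omega)$. Then
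\[
\Bigl|\int B\phi g^2-\int\nabla^\perp\phi\cdot j\Bigr|\le2\int|\phi|\,|\nabla g|\,J .
\]
\end{lemma}
\begin{proof}
In the sense of distributions, $\curl j+Bg^2=2\operatorname{Im}\bigl(\overline{(\nabla_\bA u)_1}(\nabla_\bA u)_2\bigr)$. Since $\nabla_\bA u=\frac ug(\nabla g+i\frac jg)$ where $u\ne0$, this gives
\begin{equation}\label{eq:curlj}
|\curl j+Bg^2|\le2|\nabla g|J\le|\nabla_\bA u|^2 ,
\end{equation}
which proves the claim for $\phi\in C_c^\infty(\Omega)$. If $u$ is bounded, then $j\in L^2$, and we can approximate $\phi$ in $H^1_0$ and almost everywhere by uniformly bounded test functions. In general, apply this to $u\min\{1,k/g\}$ and let $k\to\infty$ by dominated convergence.
\end{proof}

\begin{corollary}\label{cor:lower}
There is an absolute $c_0\in(0,1]$ such that every admissible pair with $B\ge B_0$, where $B_0\in[\frac12,1]$ is a constant, satisfies
\[
\int J^2\ge B_0^2\int Wg^2-C\cR(g),\qquad \|\nabla_\bA u\|^2\ge c_0\int Wg^2 .
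\]
\end{corollary}
\begin{proof}
Set $Y=|\nabla W|g+2W|\nabla g|$. Lemma \ref{lem:current} with $\phi=W$ gives $B_0\int Wg^2\le\int YJ$. Lemma \ref{lem:cacc} gives $\int Y^2\le\int Wg^2+C\cR(g)$. Hence, for $\sigma>0$,
\[
\int J^2\ge2\sigma\int YJ-\sigma^2\int Y^2\ge(2\sigma B_0-\sigma^2)\int Wg^2-C\sigma^2\cR(g).
\]
For the first claim take $\sigma=B_0$. For the second take $\sigma$ small and use $\cR(g)\le\|\nabla g\|^2+\int Wg^2$.
\end{proof}

\section{Comparison with the model operator $S$}\label{sec:S}
\subsection{Localisation of states of low energy}

In this subsection, $0<E\le e^{-1}$ and $\ell=\log(1/E)$. Let $h\in H^1(\Omega)$ solve the Neumann problem
\begin{equation}\label{eq:h}
\int\nabla h\cdot\nabla v+(c_0W+E)hv=E\int v\qquad\text{for all }v\in H^1(\Omega).
\end{equation}
By the weak maximum principle, $E/2\le h\le1$. We will use $h^{-1/4}$ as an Agmon weight. The next lemma shows that this weight is large wherever $W$ is not small.

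\begin{lemma}\label{lem:weight}
One has $W^2h\le C/\ell$ in $\Omega$.
\end{lemma}
\begin{proof}
\emph{Step 1: integral bounds.} For $x\in\R^2$ let $\chi(y)=\bigl(1-\frac4\ell\log_+|y-x|\bigr)_+$. Then
\[
\int|\nabla\chi|^2+E\int\chi^2\le8\pi/\ell+\pi E^{1/2}\le C/\ell .
\]
Taking $v=\chi^2h$ in \eqref{eq:h} gives $\int\chi^2|\nabla h|^2\le C/\ell$, and so $\int\chi|\nabla\chi||\nabla h|\le C/\ell$. The choices $v=\chi^2$ and $v=\chi^2\min\{h,\sigma\}$ with $\sigma>0$ now yield
\begin{equation}\label{eq:hint}
\int_{\Omega\cap D(x,1)}Wh\le\frac C\ell,\qquad
\int_{\Omega\cap D(x,1)\cap\{h<\sigma\}}|\nabla h|^2\le\frac{C\sigma}\ell .
\end{equation}

\emph{Step 2: a gradient bound.} Let $x\in\Omega$ and $D=D(x,\delta(x)/2)$. The inhomogeneous Harnack inequality gives $\sup_Dh\le C(\inf_Dh+E)$ and $\sup_DW\le C(\inf_DW+\delta(x)^2)$. Since $h\ge E/2$ and $W\ge c\delta^2$, both $h$ and $W$ are comparable on $D$ to their values at $x$. We have $|\Delta h|\le Wh+E$, so the interior gradient estimate and \eqref{eq:hint} with $\sigma=Ch(x)$ give
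\[
\delta(x)|\nabla h(x)|\le C\|\nabla h\|_{L^2(D)}+C\delta(x)^2\sup_D|\Delta h|
\le C\sqrt{h(x)/\ell}+C/\ell .
\]
Therefore $\delta\,|\nabla\log(h+M/\ell)|\le CM^{-1/2}$ in $\Omega$ for every $M\ge1$.

\emph{Step 3: conclusion.} Fix $x\in\Omega$ and set $\omega(y)=(h(y)+M/\ell)^{1/2}e^{-|y-x|/10}$. Choose the absolute constant $M$ so large that $|\nabla\omega|\le\omega/(8\delta)$. We apply \eqref{eq:hardy} to $\omega W$ and test the equation of $W$ with $\omega^2W$:
\[
\frac1{16}\int\frac{\omega^2W^2}{\delta^2}\le\int|\nabla(\omega W)|^2+\omega^2W^2
=\int\omega^2W+|\nabla\omega|^2W^2
\le\int\omega^2W+\frac1{64}\int\frac{\omega^2W^2}{\delta^2}.
\]
Summing the first bound in \eqref{eq:hint} over the unit discs centred in $\Z^2$ gives $\int\omega^2W\le C/\ell$. Hence $\int_D\omega^2W^2\delta^{-2}\le C/\ell$. By Step 2, this integral is at least $cW(x)^2h(x)$.
\end{proof}

\begin{proposition}\label{prop:agmon}
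Consider one of the following two situations:
\begin{enumerate}
\item[(a)] $\bA=0$, $u\in H^1(\Omega)$ and $\fq=\fs$;
\item[(b)] $(\bA,u)$ is an admissible pair with $B\ge\frac12$, and $\fq(v)=\|\nabla_\bA v\|^2$.
\end{enumerate}
If $|\fq(u,v)|\le E\|u\|\|v\|$ for all $v\in H^1_\bA$, then
\[
\cR_\bA(u)\le CE\,\ell^{-1/2}\|u\|^2 .
\]
\end{proposition}
\begin{proof}
For bounded real $f\in H^1(\Omega)$, take $v=f^2/h$ in \eqref{eq:h} and use Young's inequality. This gives
\begin{equation}\label{eq:hhardy}
\frac12\int|\nabla\log h|^2f^2+E\int\frac{f^2}h\le2\|\nabla f\|^2+\int(c_0W+E)f^2 ,
\end{equation}
which extends to all real $f\in H^1(\Omega)$ by truncation. Let $w=h^{-1/4}$, a bounded function. By \eqref{eq:hhardy} with $f=|u|$, both $wu$ and $w^2u$ lie in $H^1_\bA$. Set $X=\fq(wu)+E\|wu\|^2$. For $f=|wu|$, the right side of \eqref{eq:hhardy} is at most $3X$; in case (b) this uses Corollary \ref{cor:lower}. As $h\le1$, it follows that
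\[
\int|\nabla w|^2|u|^2=\frac1{16}\int|\nabla\log h|^2f^2\le\frac38X,\qquad \|w^2u\|^2\le\int\frac{f^2}h\le\frac{3X}E .
\]
The IMS formula now gives
\[
\frac58X\le X-\int|\nabla w|^2|u|^2=\operatorname{Re}\fq(u,w^2u)+E\|wu\|^2\le2E\|u\|\|w^2u\|\le2\sqrt{3EX}\,\|u\| .
\]
Thus $X\le CE\|u\|^2$, and consequently $\int w^2(|\nabla_\bA u|^2+W|u|^2)\le CE\|u\|^2$. By Lemma \ref{lem:weight}, $W\le C\ell^{-1/2}w^2$, which concludes the proof.
\end{proof}

\subsection{A gauge with vortices}\label{sec:gauge}

Away from the boundary, we cancel the magnetic flux by a lattice of vortices. Let $\mathcal L$ be any translate of $\sqrt{2\pi}\,\Z^2$. Fix a radial function $0\le\varrho\in C_c^\infty(D(0,\frac12))$ with integral $2\pi$, and set
\[
Z=\{z\in\mathcal L\mid d(z)\ge2\},\qquad U=\bigcup_{z\in Z}D(z,\tfrac12),\qquad F=1-\sum_{z\in Z}\varrho(\cdot-z).
\]
The set $Z$ may be empty. On $U$ we have $\delta=1$ and $W\ge c$. Let $\psi\in H^1_0(\Omega)$ solve $-\Delta\psi=F$, and put $a=-\nabla^\perp\psi$, so that $\curl a=F$.

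\begin{lemma}\label{lem:psi}
One has $|\psi|\le CW$ and $|a|\le C\delta^{-3/5}$.
\end{lemma}
\begin{proof}
The periodic function $1-\sum_{z\in\mathcal L}\varrho(\cdot-z)$ has mean zero. It therefore equals $-\Delta\psi_0$ for a smooth periodic $\psi_0$ of mean zero. It coincides with $F$ on $\{d\ge3\}$. Let $\zeta$ be the indicator function of $\{d\ge4\}$, mollified at scale $1$. By Lemma \ref{lem:W},
\[
|\Delta(\psi-\zeta\psi_0)|\le C\one_{\{d\le5\}}\le C(1-W)=-C\Delta W .
\]
The maximum principle gives $|\psi-\zeta\psi_0|\le CW$, and $\zeta\le CW$ because $\zeta=0$ on $\{d\le3\}$. The bound on $a$ follows from $W\le C\delta^{2/5}$ and the interior gradient estimate on $D(x,\delta(x)/2)$.
\end{proof}

Lemma \ref{lem:cacc} thus applies to $\psi$. It shows that $H^1_a=H^1(\Omega)$ and $\int W|a|^2|f|^2\le C\cR(|f|)$, whence
\begin{equation}\label{eq:RR}
c\,\cR(f)\le\cR_a(f)\le C\cR(f),\qquad f\in H^1(\Omega).
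\end{equation}

\begin{lemma}\label{lem:forms}
For all $f\in H^1(\Omega)$ one has $\bigl|\|\nabla_af\|^2-\fs(f)\bigr|\le C\cR(f)$.
\end{lemma}
\begin{proof}
With $g=|f|$ we have
\[
\|\nabla_af\|^2=\|\nabla f\|^2+2\int\nabla^\perp\psi\cdot\operatorname{Im}(\bar f\nabla f)+\int|\nabla\psi|^2g^2 .
\]
By Lemma \ref{lem:current} with $\bA=0$, the middle term is at most $2\int|\psi||\nabla f|^2\le C\cR(f)$ in modulus. By Lemma \ref{lem:cacc}, the last term differs from $\int F\psi g^2$ by at most $C\cR(g)$. Since $|F-1|\le CW$, it remains to show that
\begin{equation}\label{eq:psiW}
\int|\psi-W|g^2\le C\cR(g).
\end{equation}
Let $\widetilde W\in H^1_0(\Omega)$ solve $(-\Delta+1)\widetilde W=W$. Then $0\le\widetilde W\le W$, so Lemma \ref{lem:cacc} applies to $\widetilde W$. The function $(-\Delta+1)(\psi-W)=F-1+\psi$ is bounded in modulus by $CW$, so $|\psi-W|\le C\widetilde W$. We may assume that $g$ is bounded. Test the equation of $W$ with $\widetilde Wg^2$, test that of $\widetilde W$ with $Wg^2$, and subtract:
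\[
\int\widetilde Wg^2-\int W^2g^2=2\int g\nabla g\cdot(\widetilde W\nabla W-W\nabla\widetilde W)
\le2\int Wg|\nabla g|\bigl(|\nabla W|+|\nabla\widetilde W|\bigr).
\]
By Cauchy--Schwarz and Lemma \ref{lem:cacc}, the right side is at most $C\cR(g)$. This proves \eqref{eq:psiW}.
\end{proof}

To pass from $a$ to $A$, consider the vector field
\[
\alpha(x)=\sum_{z\in Z}\frac{(x-z)^\perp}{|x-z|^2}\Bigl(1-\frac1{2\pi}\int_{D(0,|x-z|)}\varrho\Bigr).
\]
It satisfies $|\alpha|\le\one_U/\dist(\cdot,Z)$, and $\curl(A-a+\alpha)$ is the sum of point masses $2\pi$ at the points of $Z$. Since $\Omega$ is simply connected, there is a smooth function $\theta:\Omega\setminus Z\to\R/2\pi\Z$ with
\begin{equation}\label{eq:theta}
\nabla\theta=A-a+\alpha .
\end{equation}
For $0<\rho\le\frac12$ set $m=\eta e^{i\theta}$, where $\eta=\min\{1,\dist(\cdot,Z)/\rho\}$.

\begin{proposition}\label{prop:transfer}
For every $u\in H^1(\Omega)$, the functions $mu$ and $\bar mu$ lie in $H^1(\Omega)$, and
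\begin{align*}
\fn(mu)&\le\fs(u)+C\cR(u)+C\rho^{-2}\int_U|u|^2,\\
\fs(\bar mu)&\le\fn(u)+C\cR_A(u)+C\rho^{-2}\int_U|u|^2 .
\end{align*}
\end{proposition}
\begin{proof}
Set $Y=e^{i\theta}(\nabla\eta+i\eta\alpha)$, so that $|Y|\le2\rho^{-1}\one_U$. By \eqref{eq:theta},
\[
\nabla_A(mu)=m\nabla_au+Yu,\qquad\nabla_a(\bar mu)=\bar m\nabla_Au+\bar Yu .
\]
Hence $|\nabla_A(mu)|^2\le|\nabla_au|^2+\one_U(|\nabla_au|^2+8\rho^{-2}|u|^2)$. The same holds with $A$ and $a$ exchanged and $\bar m$ in place of $m$. Since $\one_U\le CW$, the claims follow from Lemma \ref{lem:forms} and \eqref{eq:RR}, applied to $f=u$ and to $f=\bar mu$.
\end{proof}

\section{Bounds for the ground state energy}\label{sec:P}

On an arbitrary domain a ground state need not exist, so we use a substitute. Let $Q$ be either $N$ or the Neumann operator $-\Delta+K\delta^2$ with $K>0$, and let $\fq$ be its form. For small $\varepsilon\in(0,1)$ set
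\[
E_\varepsilon=\min\Bigl\{\fq(u)+\varepsilon\|u\|^2\Bigm|u\in H^1(\Omega),\ \int_{\{d>\varepsilon\}}|u|^2=1\Bigr\}.
\]
The minimum is attained by Rellich's theorem, and $E_\varepsilon\to\Lambda_1(Q)$ as $\varepsilon\to0$. A minimizer satisfies
\begin{equation}\label{eq:approx}
Qu=(E_\varepsilon\one_{\{d>\varepsilon\}}-\varepsilon)u,\qquad \fq(u)\le E_\varepsilon\|u\|^2 .
\end{equation}
In the non-magnetic case it can be chosen positive, and it lies in $W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$. We also note that $\Lambda_1(N)\le C$, by Proposition \ref{prop:transfer} with $u=1$ and $\rho=\frac12$.

\subsection{Lower bound}

\begin{lemma}\label{lem:groundlower}
Let $(\bA,u)$ be an admissible pair with $B\ge\frac12$. Assume that $-\nabla_\bA^2u=Vu$ in $\Omega$, where $V$ is real and $|V|\le C$. Then
\[
\|\nabla_\bA u\|^2\ge\|\nabla g\|^2+c\int\delta^2g^2 .
\]
\end{lemma}
\begin{proof}
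Test the equation with $(\delta-\sigma)_+^4u$ and let $\sigma\to0$. This gives
\[
\|\delta^2\nabla_\bA u\|^2\le C\|\delta g\|^2+4\|\delta g\|\|\delta^2\nabla_\bA u\|,
\]
so $\|\delta^2\nabla g\|\le C\|\delta g\|$. Lemma \ref{lem:current} with $\phi=\delta^2$ then yields
\[
\frac12\|\delta g\|^2\le2\int(\delta g+\delta^2|\nabla g|)J\le C\|\delta g\|\|J\| .
\]
Since $\|\nabla_\bA u\|^2=\|\nabla g\|^2+\|J\|^2$, the claim follows.
\end{proof}

Applying this to the functions in \eqref{eq:approx} with $Q=N$, we obtain:

\begin{corollary}\label{cor:groundlower}
One has $\Lambda_1(N)\ge\Lambda_1(-\Delta+c\delta^2)$.
\end{corollary}

\subsection{Upper bound}

For the upper bound, the coefficient of the gradient term must again remain exactly $1$. We therefore adapt the gauge to the modulus of the trial function. By duality, this requires a weighted Hardy inequality.

\begin{lemma}\label{lem:whardy}
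Let $t>0$, and let $f\in H^1(\Omega)$ be positive with $\int\nabla f\cdot\nabla v+Vfv=0$ for all $v\in H^1(\Omega)$. Assume that $V$ is bounded, that $|V|\le Ct^{-2}$ on $\{d\le4t\}$, and that $Vd^2\le\frac1{32}$ on $\{d\le2t\}$. Then for all real $\phi\in C_c^\infty(\Omega)$,
\[
\int_{\{d\le t\}}\frac{\phi^2}{d^2f^2}\le C\int\frac{|\nabla\phi|^2}{f^2}.
\]
\end{lemma}
\begin{proof}
Let $\phi_1=\phi\min\{1,(2-d/t)_+\}$ and $v=\phi_1/f$. We integrate by parts, using $\Delta\log f=V-|\nabla\log f|^2$, and then apply \eqref{eq:hardy}:
\[
\int\frac{|\nabla\phi_1|^2}{f^2}=\int|\nabla v|^2+\bigl(2|\nabla\log f|^2-V\bigr)v^2\ge\frac1{32}\int\frac{v^2}{d^2}.
\]
It therefore suffices to prove
\begin{equation}\label{eq:layer}
\int_{\{t\le d\le2t\}}\frac{\phi^2}{f^2}\le Ct^2\int\frac{|\nabla\phi|^2}{f^2}.
\end{equation}

Let $t\le d(x)\le2t$ and $D=D(x,t/2)$. By Harnack's inequality, $f$ is comparable to $f(x)$ on $D$. Let $x^*\in\partial\Omega$ be a nearest boundary point to $x$. Choose $\chi\in C_c^\infty(D(x^*,4t))$ with $\chi=1$ on $D(x^*,3t)$ and $|\nabla\chi|\le C/t$. Testing the Neumann problem with $\chi^2/(f+\sigma)$ and letting $\sigma\to0$ gives
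\begin{equation}\label{eq:logf}
\int_{\Omega\cap D(x^*,3t)}|\nabla\log f|^2\le\int4|\nabla\chi|^2+2|V|\chi^2\le C .
\end{equation}

For $|r-d(x)|<t/4$, the circle $\partial D(x^*,r)$ meets $D$ in an arc of length at least $t/2$. Let $\Gamma_r$ be the component of $\Omega\cap\partial D(x^*,r)$ containing this arc. The circle surrounds $x^*$, so it does not lie in $\Omega$. Hence $\phi$ vanishes near the ends of $\Gamma_r$. By \eqref{eq:logf}, the radii $r$ with $\int_{\Gamma_r}|\nabla\log f|^2\le C/t$ form a set of measure at least $t/4$. For these radii, $f$ is comparable to $f(x)$ on all of $\Gamma_r$, and so
\[
\sup_{\Gamma_r}\phi^2\le Ct\int_{\Gamma_r}|\nabla\phi|^2\le Ctf(x)^2\int_{\Gamma_r}\frac{|\nabla\phi|^2}{f^2}.
\]
The corresponding arcs $D\cap\Gamma_r$ fill a set $D'\subset D$ of area at least $t^2/8$. Integration in $r$ gives
\[
\int_{D'}\frac{\phi^2}{f^2}\le Ct^2\int_{\Omega\cap D(x,5t)}\frac{|\nabla\phi|^2}{f^2}.
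\]
By the Poincar\'e inequality on $D$, we may replace $D'$ by $D$. Summing over a maximal $t/2$-separated set of points $x$ in $\{t\le d\le2t\}$ proves \eqref{eq:layer}.
\end{proof}

\begin{proposition}\label{prop:groundupper}
There is an absolute constant $K$ such that $\Lambda_1(N)\le\Lambda_1(-\Delta+K\delta^2)$.
\end{proposition}
\begin{proof}
Let $K=2^{-10}t^{-4}$, where $t\le\frac1{16}$ will be chosen at the end. Constants below do not depend on $t$. We may assume $\Lambda_1(-\Delta+K\delta^2)<\Lambda_1(N)\le C$. Let $f$ be the positive function from \eqref{eq:approx} for $Q=-\Delta+K\delta^2$, with $\varepsilon$ so small that $E_\varepsilon\le C$. Lemma \ref{lem:whardy} applies with $V=K\delta^2+\varepsilon-E_\varepsilon\one_{\{d>\varepsilon\}}$, because $Vd^2\le16Kt^4+4t^2\le\frac1{32}$ on $\{d\le2t\}$.

We first modify $a$ near the boundary. Set $\xi=\min\{1,(2d/t-1)_+\}$ and $F'=\curl((1-\xi)a)$. By Lemma \ref{lem:psi},
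\[
|F'|\le Ct^{-8/5}\one_{\{d\le t\}},\qquad|\xi a|\le Ct^{-8/5}\delta .
\]
Lemma \ref{lem:whardy} gives $|\int F'\phi|\le Ct^{-8/5}\|\delta f\|\,\|f^{-1}\nabla^\perp\phi\|$ for $\phi\in C_c^\infty(\Omega)$. By the Riesz representation theorem, there is a real vector field $b'$ with $\curl b'=F'$ and $\|fb'\|\le Ct^{-8/5}\|\delta f\|$. The field $b=\xi a+b'\in L^2_{\rm loc}(\Omega)$ thus satisfies
\[
\curl b=\curl a,\qquad\|fb\|^2\le Ct^{-16/5}\|\delta f\|^2 .
\]
As $\Omega$ is simply connected, $a-b=\nabla\vartheta$ for some real $\vartheta\in H^1_{\rm loc}(\Omega)$.

We carry out this construction for the two lattices $\mathcal L_1=\sqrt{2\pi}\,\Z^2$ and $\mathcal L_2=\sqrt{2\pi}\,(\Z+\frac12)^2$, and mark the resulting objects by $k=1,2$. The sets $U_1$ and $U_2$ are disjoint. Choose smooth $\eta_1,\eta_2$ with $\eta_1^2+\eta_2^2=1$ and $|\nabla\eta_k|\le C\one_{U_1\cup U_2}$, such that $\eta_k=0$ within distance $\frac14$ of $Z_k$. Put $u_k=\eta_ke^{i(\theta_k+\vartheta_k)}f$. By \eqref{eq:theta},
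\[
|\nabla_Au_k|^2=|\nabla(\eta_kf)|^2+\eta_k^2f^2|\alpha_k-b_k|^2 .
\]
Hence $u_k\in H^1(\Omega)$, $\|u_1\|^2+\|u_2\|^2=\|f\|^2$, and the IMS formula gives
\[
\fn(u_1)+\fn(u_2)\le\|\nabla f\|^2+Ct^{-16/5}\|\delta f\|^2 .
\]
Since $16/5<4$, we can fix $t$ so that $Ct^{-16/5}\le K$. Then the right side is at most $E_\varepsilon\|f\|^2$. So $\Lambda_1(N)\le E_\varepsilon$, and we let $\varepsilon\to0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{The comparison theorems}

\begin{proof}[Proof of the estimates in Theorem \ref{thm:main}]
By scaling, let $\lambda=1$. Let $(Q,\widetilde Q)$ be either $(S,N)$ or $(N,S)$, and let $E>\Lambda_n(Q)$. The spectral subspace $\mathcal V$ of $Q$ for $[0,E]$ has dimension at least $n$. For $u\in\mathcal V$ set $\tilde u=mu$ in the first case and $\tilde u=\bar mu$ in the second. Let $\tilde\fq$ be the form of $\widetilde Q$, and let $E_0\le e^{-1}$ be a small absolute constant.

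Suppose that $E\le E_0$, and take $\rho=\frac12$. Proposition \ref{prop:agmon} applies to every $u\in\mathcal V$. Since $1-|m|^2\le\one_U\le CW^2$, Proposition \ref{prop:transfer} gives
\[
\tilde\fq(\tilde u)\le E(1+C\ell^{-1/2})\|u\|^2,\qquad\|\tilde u\|^2\ge(1-CE\ell^{-1/2})\|u\|^2 .
\]
If $E_0$ is small enough, the Min-Max principle yields $\Lambda_n(\widetilde Q)\le E(1+C\ell^{-1/2})$.

Suppose that $E>E_0$. The Poincar\'e inequality on the discs $D(z,\rho)$, $z\in Z$, gives
\[
\|u\|^2\le C\|\tilde u\|^2+C\rho^2\|\nabla|u|\|^2\le C\|\tilde u\|^2+C\rho^2E\|u\|^2 .
\]
Take $\rho=cE^{-1/2}$ with $c$ so small that $\rho\le\frac12$ and the last term can be absorbed. By Proposition \ref{prop:transfer}, $\tilde\fq(\tilde u)\le CE\|u\|^2\le CE\|\tilde u\|^2$. Thus $\Lambda_n(\widetilde Q)\le CE$.

Letting $E\to\Lambda_n(Q)$, we obtain for both choices of $(Q,\widetilde Q)$
\[
\Lambda_n(\widetilde Q)\le\Lambda_n(Q)\Bigl(1+\frac C{\sqrt{\log(2+1/\Lambda_n(Q))}}\Bigr).
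\]
In particular, $\Lambda_n(N)$ and $\Lambda_n(S)$ are comparable. The two logarithms are then comparable as well, and \eqref{eq:main} follows.
\end{proof}

\begin{proof}[Proof of the optimality in Theorem \ref{thm:main}]
Let $\lambda=1$, let $\rho>0$ be small, and put $R=\exp(\rho^{-4})$. Let $\Omega_M$ be $D(0,R)$ with $M$ equally spaced radial slits $\{\rho\le|x|<R\}$ removed. For a bounded $V\ge0$ supported in $[0,\rho]$, let $\nu(V)$ be the lowest eigenvalue of the form $\int_0^R(|f'|^2+V|f|^2)\,r\ddd r$ in $L^2((0,R),r\ddd r)$. Set
\[
V_N=\frac{r^2}4\one_{[0,\rho]},\qquad V_S=\Bigl(1-\frac{I_0(r)}{I_0(\rho)}\Bigr)\one_{[0,\rho]} .
\]
On a circle of radius $r<\rho$, the angular part of the magnetic form is bounded below by $\min_{k\in\Z}(k/r-r/2)^2=r^2/4$. Dropping the angular part for $r>\rho$, we get $\Lambda_1(N_1^{\Omega_M})\ge\nu(V_N)$. As $M\to\infty$, Lemma \ref{lem:W} shows that $W\to0$ uniformly on $\{|x|\ge\rho\}$. By the maximum principle, $W-V_S(|\cdot|)\to0$ uniformly in $\Omega_M$. Radial trial functions then give $\limsup_{M\to\infty}\Lambda_1(S_1^{\Omega_M})\le\nu(V_S)$.

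Let $V$ be $V_N$ or $V_S$, and put $\gamma=\int_0^\rho Vr\ddd r$. Then $\gamma_N=\rho^4/16$ and $\gamma_S=\rho^4/16-\rho^6/96+\mathcal O(\rho^8)$. The regular zero-energy solution $\varphi$ with $\varphi(\rho)=1$ is $1+\mathcal O(\rho^4)$ on $[0,\rho]$, so $\rho\varphi'(\rho)=\gamma(1+\mathcal O(\rho^4))$. For $r,r'\ge\rho$, the Green kernel of the radial operator is therefore
\[
\frac1{\rho\varphi'(\rho)}+\log\frac{\min\{r,r'\}}\rho=\frac1\gamma+\log\frac R\rho+\log\frac{\min\{r,r'\}}R+\mathcal O(1).
\]
For $r<\rho$ and any $r'$, it is $\mathcal O(\rho^{-4}+|\log r|)$. Thus it differs from the constant kernel $\gamma^{-1}+\log(R/\rho)$ by $\mathcal O(R^2)$ in Hilbert--Schmidt norm, and
\[
\frac1{\nu(V)}=\frac{R^2}2\Bigl(\frac1\gamma+\log\frac R\rho+\mathcal O(1)\Bigr).
\]
It follows that $\nu(V_N)/\nu(V_S)=1+(\frac8{51}+o(1))\rho^2$ and $\log(1/\nu(V_S))\sim2\rho^{-4}$ as $\rho\to0$. For small $\rho$ and large $M$, inequality \eqref{eq:main} on $\Omega_M$ with $n=1$ is therefore reversed, with a smaller absolute constant.
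\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ground}]
Let $\lambda=1$. For $K\ge1$, the potential of $P^\Omega_{1/K}$ is at most $\delta^2/K$, and that of $P^\Omega_K$ is at least $K\delta^2$. The two inequalities follow from Corollary \ref{cor:groundlower} and Proposition \ref{prop:groundupper}. The last statement holds because the potential of $P_\lambda^\Omega$ increases with $\lambda$.
\end{proof}

\subsection{Growth of the eigenvalues}

In this subsection, constants may depend on $\Omega$. A straight crosscut is an open segment $\Gamma\subset\Omega$ with both endpoints on $\partial\Omega$. We use the following characterization \cite{NV}, \cite[Section 5.2]{Po}: a bounded simply connected domain is a John domain if and only if there is $C$ such that, for every straight crosscut $\Gamma$ of length $l$, one of the two components of $\Omega\setminus\Gamma$ has diameter at most $Cl$.

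\begin{proof}[Proof of Theorem \ref{thm:john}]
(i) Put $r=\lambda^{-1/2}$. By Theorem \ref{thm:ground}, linear growth is equivalent to
\begin{equation}\label{eq:linear}
\|f\|^2\le C\Bigl(r^2\|\nabla f\|^2+\int\min\{1,d^2/r^2\}f^2\Bigr)
\end{equation}
for all real $f\in H^1(\Omega)$ and all small $r$.

Assume that $\Omega$ is a John domain. We use the standard potential estimate. Let $f$ be smooth in $\Omega$ and $d(x)<r\le d(x_0)/2$. The John curve $\gamma$ from $x$ has length at least $r$. The disc $D_\sigma=D(\gamma(\sigma),c_J\sigma/2)$ lies in $D(x,2\sigma)\cap\{d\ge c_J\sigma/2\}$. The mean of $f$ over $D_\sigma$ tends to $f(x)$ as $\sigma\to0$, and its derivative in $\sigma$ is bounded by $C\sigma^{-2}\int_{D_\sigma}|\nabla f|$. Integration over $0<\sigma<r$ gives
\[
|f(x)|\le C\int_{\Omega\cap D(x,2r)}\frac{|\nabla f(y)|}{|x-y|}\ddd y+\frac C{r^2}\int_{D(x,2r)\cap\{d\ge c_Jr/2\}}|f| .
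\]
Young's convolution inequality now yields \eqref{eq:linear}.

Conversely, assume \eqref{eq:linear}. The contribution of $\{d\le cr\}$ to the last integral can be absorbed, so
\[
\|f\|^2\le C\sigma^2\|\nabla f\|^2+C\int_{\{d>\sigma\}}f^2
\]
for all small $\sigma$. Take $\sigma^2=|\{f\ne0\}|$ and cover $\{d>\sigma\}$ with bounded overlap by discs of radius $\sigma$ contained in $\Omega$. On each of them, $f$ vanishes on more than half of the area. By the Poincar\'e inequality, there is $v_0>0$ such that
\begin{equation}\label{eq:FK}
\|f\|^2\le C_1\,|\{f\ne0\}|\,\|\nabla f\|^2\qquad\text{whenever }|\{f\ne0\}|\le v_0 .
\end{equation}

Next we derive a volume bound by a well-known iteration, see \cite{Ca}. Let $\Omega(x,\sigma)$ be the component of $\Omega\cap D(x,\sigma)$ containing $x$, and let $\Theta(\sigma)=|\Omega(x,\sigma)|/\sigma^2$. If $|\Omega(x,\sigma)|\le v_0$, then \eqref{eq:FK} for $f=(\sigma-|\cdot-x|)\one_{\Omega(x,\sigma)}$ gives $\Theta(\sigma/2)\le16C_1\Theta(\sigma)^2$. If moreover $\Theta(\sigma)<1/(32C_1)$, iteration gives $\Theta(2^{-k}\sigma)\to0$, whereas this limit is $\pi$. Hence
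\begin{equation}\label{eq:vol}
|\Omega(x,\sigma)|\ge\min\{v_0,c\sigma^2\}\qquad\text{for all }x\in\Omega,\ \sigma>0 .
\end{equation}

Fix a compact connected set $\Omega_0\subset\Omega$ with $|\Omega\setminus\Omega_0|\le v_0$. Let $\Gamma$ be a straight crosscut of length $l$, and put the origin at its midpoint. If $l\ge\dist(\Omega_0,\partial\Omega)$, the crosscut condition holds because $\Omega$ is bounded. Otherwise, one component $G$ of $\Omega\setminus\Gamma$ does not meet $\Omega_0$. With $R=\sup_{y\in G}|y|$ we have $|G|\le\min\{v_0,\pi R^2\}$. Suppose that $R\ge8l$, and set
\[
f(y)=\one_G(y)\min\Bigl\{1,\frac{\log_+(|y|/l)}{\log(R/4l)}\Bigr\}.
\]
Then $f\in H^1(\Omega)$ and $\|\nabla f\|^2\le2\pi/\log(R/4l)$. Choose $x\in G$ with $|x|>R/2$. The set $\Omega(x,R/4)$ does not meet $\Gamma$, so it lies in $G$, and $f=1$ there. By \eqref{eq:vol} and \eqref{eq:FK},
\[
c|G|\le\|f\|^2\le\frac{2\pi C_1|G|}{\log(R/4l)} .
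\]
Thus $R\le Cl$, and $\Omega$ is a John domain.

(ii) Cover $\partial\Omega$ by finitely many graph charts. In each of them, a point at small vertical distance $\sigma$ from the graph has $d\ge c\sigma^q$. Let $l=\lambda^{-1/(q+1)}$. For large $\lambda$, the potential of $P^\Omega_\lambda$ is at least $cl^{-2}$ where $\sigma\ge l$, and also outside the charts. On each vertical segment,
\[
\int_0^lf^2\ddd\sigma\le2\int_l^{2l}f^2\ddd\sigma+2l^2\int_0^{2l}|\partial_\sigma f|^2\ddd\sigma .
\]
Hence $\Lambda_1(P_\lambda^\Omega)\ge cl^{-2}$, and Theorem \ref{thm:ground} applies.

(iii) By Lemma \ref{lem:W}, the bounded potential $\lambda W_\lambda$ tends to zero at $\partial\Omega$. It is therefore a form-compact perturbation, so $\Lambda_n(S_\lambda^\Omega)\le\Sigma$. The same lemma shows that $\lambda W_\lambda\to+\infty$ locally uniformly in $\Omega$ as $\lambda\to+\infty$. Thus normalised functions $f_k$ with bounded energy for $S^\Omega_{\lambda_k}$, $\lambda_k\to+\infty$, tend weakly to zero, which forces $\liminf\|\nabla f_k\|^2\ge\Sigma$. Consequently $\Lambda_n(S^\Omega_\lambda)\to\Sigma$, and Theorem \ref{thm:main} concludes the proof.
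\end{proof}

\subsection{The third critical field}

Put $\lambda=\kappa H$. We need to know that the induced field is not much weaker than the applied one.

\begin{lemma}\label{lem:GL}
Let $H\ge\kappa\ge1$ and $\inf\mathcal G<0$. Then there is an admissible pair $(\bA,\Psi)$ with $\Psi\ne0$ and $|\Psi|\le1$ such that
\begin{equation}\label{eq:GL}
\int\nabla_\bA\Psi\cdot\overline{\nabla_\bA v}=\kappa^2\int(1-|\Psi|^2)\Psi\bar v\qquad\text{for all }v\in H^1_\bA ,
\end{equation}
and $B\ge(1-\varepsilon_\kappa)\lambda$ in $\Omega$, where $\varepsilon_\kappa=(1+|\Omega|^{1/2})\kappa^{-2/3}$.
\end{lemma}
\begin{proof}
Along a minimizing sequence we may assume $|\Psi|\le1$, by truncation. By a change of gauge we may also assume $\bA=\nabla^\perp\phi$ with $\phi\in H^1_0(\Omega)$. The sequence is then bounded in $H^1_{\rm loc}(\Omega)$. Lower semicontinuity and dominated convergence give a minimizer $(\Psi,\bA)$ of the same form. It satisfies \eqref{eq:GL} and is smooth in $\Omega$ by interior regularity. Set $\beta=B-\lambda$ and $g=|\Psi|$. Since the energy is negative, $\Psi\ne0$ and $\|\beta\|^2\le\kappa^2|\Omega|/2$.

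Varying $\bA$ in the direction $\nabla^\perp\phi$, where $\phi\in H^1_0(\Omega)$ and $\Delta\phi\in L^2(\Omega)$, gives $\int\beta\Delta\phi=\int j\cdot\nabla^\perp\phi$. As $j\in L^2(\Omega)$, this identifies $\beta$ with the solution in $H^1_0(\Omega)$ of $\Delta\beta=-\curl j$. By \eqref{eq:GL} and \eqref{eq:curlj},
\[
\Delta(g^2-2\beta)=2|\nabla_\bA\Psi|^2-2\kappa^2(1-g^2)g^2+2\curl j\ge-\kappa^2/2-2Bg^2 .
\]
Set $w=(g^2-2\beta-1)_+$. Where $w>0$ we have $\beta<0$ and so $Bg^2\le\lambda$. Since $\kappa^2\le\lambda$, Kato's inequality gives $\Delta w\ge-3\lambda$ in $\Omega$. Moreover $0\le w\le2|\beta|$, so $w\in H^1_0(\Omega)$. Test with $\chi\min\{1,w/\sigma\}$, where $0\le\chi\in C_c^\infty(\R^2)$, and let $\sigma\to0$. This shows that the extension of $w$ by zero satisfies $\Delta w\ge-3\lambda$ in $\R^2$. The mean value inequality on $D(x,r)$ gives
\[
-2\beta(x)\le1+w(x)\le1+\frac{2\|\beta\|}{\sqrt\pi\,r}+\frac38\lambda r^2\le1+\frac{\kappa|\Omega|^{1/2}}r+\lambda r^2 .
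\]
For $r=\kappa^{-1/3}$ the right side is at most $2\varepsilon_\kappa\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GL}]
If $\Lambda_1(N_\lambda^\Omega)<\kappa^2$, then $\mathcal G(\sigma u,\lambda A)<0$ for a suitable bounded $u$ and small $\sigma>0$. The two sufficient conditions for superconductivity thus follow from Theorems \ref{thm:ground} and \ref{thm:main}.

Now assume that the sample is superconducting, that $H\ge\kappa$, and that $\varepsilon_\kappa\le\frac12$. The last condition is the assumption on $\kappa$ in (i). Dilate the pair from Lemma \ref{lem:GL} by $\sqrt\lambda$, and set $E=\kappa/H\le1$. The new pair has $B\ge1-\varepsilon_\kappa$ and satisfies \eqref{eq:GL} with $E$ in place of $\kappa^2$. In particular, $\|\nabla_\bA\Psi\|^2<E\|\Psi\|^2$.

By Lemma \ref{lem:groundlower}, $\|\nabla g\|^2+c\|\delta g\|^2<E\|g\|^2$. In the original scale this gives $\Lambda_1(P^\Omega_{\lambda/K})<\kappa^2$ for an absolute $K\ge1$, and hence $H\le KH_*(\kappa)$. For $H<\kappa$ this bound is trivial. This proves (i).

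If $E\le e^{-1}$, Corollary \ref{cor:lower} and Proposition \ref{prop:agmon} give
\[
(1-\varepsilon_\kappa)^2\,\fs(g)\le\|\nabla_\bA\Psi\|^2+C\cR_\bA(\Psi)\le E\bigl(1+C\ell^{-1/2}\bigr)\|g\|^2 .
\]
In the original scale, this implies
\[
\Lambda_1(S^\Omega_{\kappa H})\le\frac{\kappa^2}{(1-\varepsilon_\kappa)^2}\Bigl(1+\frac C{\sqrt{\log(H/\kappa)}}\Bigr).
\]
The right side is at most $(1+\varepsilon)\kappa^2$ once $\kappa$ and $H/\kappa$ are large enough, which proves (ii).
\end{proof}

\end{document}
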